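\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[A linear bound for free actions]{Optimal filtrations and a linear bound for free actions on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $C$ such that, for every prime $p$, every finite $p$-group of rank $r$ acts freely and smoothly on a product of at most $Cr$ spheres. The same holds for every finite solvable group. The actions are built along a normal series using equivariant vector bundles. The series is found with the help of a canonical real-valued central filtration of a $p$-group.
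\end{abstract}

\maketitle

\section{Introduction}

The rank of a finite group $G$ is the largest $r$ such that $(\bbZ/p)^r\leq G$ for some prime $p$. By a theorem of Smith \cite{smith}, only groups of rank at most one can act freely on a sphere. Heller \cite{heller} proved the corresponding bound for a product of two spheres. In the opposite direction, Benson and Carlson \cite{bc} conjectured that a group of rank $r$ acts freely on a finite complex with the homotopy type of a product of $r$ spheres.

For $p$-groups there is a smooth form of this conjecture \cite[Conjecture 1.1]{yalcin}: a $p$-group of rank $r$ should act freely and smoothly on a product of $r$ spheres. In rank two, the homotopy version is due to Adem and Smith \cite{as}. The smooth version was proved for $p\geq5$ by Adem, Davis and \"Unl\"u \cite{adu}, and for all primes by \"Unl\"u and Yal\c c\i n \cite{uy}. In rank three and for odd $p$, the two versions are due to Klaus \cite{klaus} and Yal\c c\i n \cite{yalcin}. The conjecture also holds for $p$-groups of class two \cite{uy2}.

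Here we treat all ranks and all primes, and prove the conjecture up to a constant factor.

\begin{theorem}\label{thm:p}
There is an absolute constant $C$ such that, for every prime $p$, every finite $p$-group of rank $r\geq1$ acts freely and smoothly on a product of at most $Cr$ spheres.
\end{theorem}

No relation between $p$ and $r$ is assumed, and the spheres and their product carry the standard smooth structures. For $p=2$, VandeBogert \cite{vdb} has recently shown that at least $r$ spheres are needed. So for every finite $2$-group, the rank determines the least possible number of spheres up to an absolute factor.

The construction can be carried out at all primes simultaneously, which gives a stronger statement.

\begin{theorem}\label{thm:solv}
There is an absolute constant $C$ such that every finite solvable group of rank $r\geq1$ acts freely and smoothly on a product of at most $Cr$ spheres.
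\end{theorem}

Milnor's theorem on dihedral groups \cite{milnor} shows that one cannot take $C=1$ in Theorem \ref{thm:solv}. We do not decide whether one can take $C=1$ in Theorem \ref{thm:p}. Our constant is effective but very large. We also leave open the case of nonsolvable groups.

As in \cite{uy}, we add one sphere at a time, using the bundle construction of L\"uck and Oliver \cite{lo}. Given a normal subgroup $N$ of a $p$-group $G$, one extra sphere lowers the largest order of $G_x\cap N$ by a factor of at least $p$. The number of spheres is therefore governed by the following invariant.

\begin{definition}\label{def:nu}
Let $1=N_0\leq\dots\leq N_k=G$ be characteristic subgroups of a finite group $G$. Let $p^{m_i}$ be the largest order of a $p$-subgroup $H\leq N_i$ with $H\cap N_{i-1}=1$. We write $\nu_p(G)$ for the minimum of $m_1+\dots+m_k$ over all such series.
\end{definition}

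Most of the paper is devoted to proving that $\nu_p(G)=O(r)$. The derived series is not enough, because the derived length is unbounded. Nor can we simply count the order, since a $p$-group of rank $r$ may need quadratically many generators \cite{olshanskii}. Our main tool is the central filtration whose weights are closest to $1$ in the sense of least squares. It is modelled on Kempf's optimal filtrations \cite{kempf} and on Nikolayevsky's pre-Einstein derivations \cite{nikolayevsky}. One of the estimates we need, Theorem \ref{thm:classtwo}(i), amounts to the $p$-group case of Pyber's question on large abelian sections (see \cite{pyber, es}). We know of no published proof, so we include a complete one.

Section \ref{sec:filt} introduces the optimal filtration, and Section \ref{sec:repl} collects some replacement lemmas. In Section \ref{sec:two} we use them to find large subgroups of class two. The bound on $\nu_p(G)$ is proved in Section \ref{sec:series}, and Theorems \ref{thm:p} and \ref{thm:solv} are proved in Section \ref{sec:actions}.

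\section{Optimal filtrations}\label{sec:filt}

All groups are finite, and the constants implied by $O(\cdot)$ are absolute. For a $p$-group $X$, we call $\ell(X)=\log_p|X|$ its \emph{length}. We write $d(X)$ for its minimal number of generators and $X'$ for its derived subgroup.

A \emph{filtration} of a $p$-group $G$ is a function $v:G\to[0,\infty]$, infinite exactly at the identity, such that
$$v(xy^{-1})\geq\min\{v(x),v(y)\},\qquad v([x,y])\geq v(x)+v(y).$$
The sets $G_{\geq t}=\{v\geq t\}$ and $G_{>t}=\{v>t\}$ are normal subgroups. We count the value $t$ with multiplicity $\ell(G_{\geq t}/G_{>t})$, and write $\sum f(v)$ for the sum of $f$ over these $\ell(G)$ values.

\begin{definition}
Let $\tau(G)$ be the maximum of $\sum v(2-v)$ over all filtrations of $G$. A filtration attaining it is called \emph{optimal}.
\end{definition}

The maximum exists because the filtrations refined by a given chief series form a closed cone in $\bbR^{\ell(G)}$. For an optimal $v$ we have
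\begin{equation}\label{eq:defect}
\ell(G)-\tau(G)=\sum(1-v)^2 .
\end{equation}
If $G$ is abelian, then $\tau(G)=\ell(G)$.

Let $v$ and $w$ be two filtrations. Two chains of normal subgroups generate a distributive lattice. So the values can be listed as $\ell(G)$ pairs $(v_i,w_i)$ in such a way that the length of any product of subgroups $\{v\geq s\}\cap\{w\geq t\}$ is the number of pairs in the union of the corresponding quadrants. Sums involving both $v$ and $w$ are taken over these pairs. For $\eta\geq0$, the products over $s+\eta t\geq c$ are the terms of a filtration with values $v_i+\eta w_i$.

\begin{lemma}\label{lem:opt}
Let $v$ be optimal, let $w$ be any filtration, and put $\tau=\tau(G)$.
\begin{enumerate}
\item[(i)] We have $\sum v=\sum v^2=\tau$, $\ \sum w(1-v)\leq0$, and $\tau-\sum w(2-w)\geq\sum(v-w)^2$. In particular, $v$ is unique.
\item[(ii)] $v(x)<2$ for all $x\neq1$.
\item[(iii)] $\tau/8\leq\ell(G_{\geq1/2})\leq2\tau$.
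\item[(iv)] If $Z$ is central and $0<\theta\leq1/2$, then $\ell(Z\cap G_{\geq2-\theta})\leq4\theta\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two assertions of (i) follow by rescaling $v$ and by differentiating along $v+\eta w$. They imply the third.

Consider the graded Lie ring $L=\bigoplus_{t>0}L_t$, where $L_t=G_{\geq t}/G_{>t}$, with $G$ acting by conjugation. For a $G$-invariant graded subring $S$, put
$$e(S)=\sum_{t>0}(1-t)\,\ell(L_t/S_t).$$
Lower $v$ by $\eta$ on the elements of positive value whose leading term is not in $S$. For small $\eta>0$ the result is again a filtration, so optimality gives
\begin{equation}\label{eq:subring}
e(S)\geq0 .
\end{equation}

Let $\xi:S_c\to\bbQ/\bbZ$ be an invariant homomorphism, extended by zero to the other degrees. By the Jacobi identity, the radical $S^\xi=\{x\in S:\xi([x,S])=0\}$ is an invariant graded subring. It contains $S_t$ for $t\geq c$. For $0<t<c$, the groups $S_t/S_t^\xi$ and $S_{c-t}/S_{c-t}^\xi$ are dual. Hence
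\begin{equation}\label{eq:radical}
e(S^\xi)=e(S)+(1-c/2)\,\ell(S/S^\xi).
\end{equation}
If $S_c\neq0$, we can choose $\xi$ of order $p$. Then $S^\xi\cap\ker\xi$ is also an invariant graded subring, with $e$-value $e(S^\xi)+1-c$. We call the passage from $S$ to this subring a \emph{step in degree $c$}.

A step from $L$ in a degree $c\geq2$ would contradict \eqref{eq:subring}. This proves (ii). The upper bound in (iii) follows from $\sum v=\tau$. The values below $1/2$ contribute at most $\tau/2$ to $\sum v^2$, so (ii) gives the lower bound.

For (iv), start from $L$ and take steps in degrees $c\geq2-\theta$ until the subring vanishes in these degrees. In each step, at least half of $S/S^\xi$ lies in degrees $\geq1/2$. So the numbers $\ell(S/S^\xi)$ add up to at most $4\tau$. The leading terms of $Z\cap G_{\geq2-\theta}$ span a central subgroup $\bar Z$ of $L$ of the same length, and each step lowers $\ell(S\cap\bar Z)$ by at most one. Thus there are at least $\ell(\bar Z)$ steps, and \eqref{eq:subring} gives $0\leq2\theta\tau-(1-\theta)\ell(\bar Z)$.
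\end{proof}

From now on, $G_{\geq t}$ refers to the optimal filtration. These subgroups are characteristic. By (ii), $G_{\geq1}$ is abelian, $G_{\geq2/3}$ has class at most two, and $G_{\geq1/2}$ is metabelian.

\begin{lemma}\label{lem:mono}
Let $G$ be a nontrivial $p$-group.
\begin{enumerate}
\item[(i)] If $X$ is a section of $G$, then $0\leq\tau(G)-\tau(X)\leq\ell(G)-\ell(X)$. In particular, every abelian section has length at most $\tau(G)$.
\item[(ii)] If $Z$ is central, then $\tau(G)\geq\tau(G/Z)+\ell(Z)^3/(128\,\tau(G)^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be central, and pull back the optimal filtration of $G/Z$ to a function $w$ on $G\smallsetminus Z$. We claim that $w(x)+w(y)\leq2$ whenever $[x,y]\neq1$. Suppose that the largest such sum is $c>2$. If $x,y$ attain it, then $w(x),w(y)>0$ and $[x,y]\in Z$. Giving $Z\smallsetminus1$ the value $c$ defines a filtration of $G$. Its Lie ring is a central extension of the Lie ring $L$ of $G/Z$ by $Z$, placed in degree $c$. Choose $\xi:Z\to\bbQ/\bbZ$ with $\xi([x,y])\neq0$. The radical of $\xi$ maps onto a proper invariant graded subring $S$ of $L$. As in \eqref{eq:radical}, we get $e(S)=(1-c/2)\ell(L/S)<0$, contradicting \eqref{eq:subring}.

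So giving $Z\smallsetminus1$ the value $2$ makes $w$ a filtration of $G$, with $\sum w(2-w)=\tau(G/Z)$. By induction, $\tau$ does not increase on passing to quotients. If $K$ is normal in $G$, its optimal filtration is $G$-invariant and extends by zero to $G$. All subgroups are subnormal, so $\tau(X)\leq\tau(G)$ for every section $X$. The values of the filtration induced on $X$ by the optimal filtration $v$ of $G$ form a sublist of those of $v$. Since $v(2-v)\leq1$, this completes (i).

For (ii), put $\theta=\ell(Z)/(8\tau(G))\leq1/8$. By Lemma \ref{lem:opt}(iv), at least $\ell(Z)/2$ of the pairs $(v_i,w_i)$ have $w_i=2$ and $v_i<2-\theta$. Lemma \ref{lem:opt}(i) now gives $\tau(G)-\tau(G/Z)\geq\theta^2\ell(Z)/2$.
\end{proof}

\section{Replacement lemmas}\label{sec:repl}

In this section and the next, all groups are $p$-groups and all modules are finite abelian $p$-groups. We say that $K$ has \emph{height} at most $h$ on a module $M$ if $[M,K,\dots,K]=0$, with $h$ copies of $K$. Equivalently, the $h$-th power of the augmentation ideal of $K$ annihilates $M$.

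The first lemma is an argument of Thompson \cite{thompson}. Versions of part (ii) are due to Laffey \cite{laffey} and to Gonz\'alez-S\'anchez and Klopsch \cite{gk}.

\begin{lemma}\label{lem:thompson}
\mbox{}
\begin{enumerate}
\item[(i)] Every group $X$ has a subgroup $K$ of class at most two with $|K/K'|\geq|X/X'|$.
\item[(ii)] If $K\trianglelefteq Q$, then $K$ contains a subgroup $K_0\trianglelefteq Q$ of class at most two and exponent at most $p^4$ with $\ell(K_0)\geq d(K)$.
\item[(iii)] If $X=K\ltimes B$, where $K$ has class at most two and $B$ is abelian, then the subgroup in (i) can be taken of the form $K_0\ltimes B_0$ with $K_0\leq K$ and $B_0\leq B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be $0$ or $p^2$, and put $D(X)=X'X^q$. Suppose that $[D(X),X]\neq1$, and let $Y\trianglelefteq X$ have index $p$ in it. Put
$$C=\{x\in X:[x,D(X)]\leq Y\},\qquad D_0=\{y\in D(X):[X,y]\leq Y\}.$$
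The commutator pairing shows that $|X:C|=|D(X):D_0|>1$. The three subgroups lemma gives $C'\leq D_0$. For $x\in C$ and $y\in X$ we have, modulo $Y$,
$$[x^q,y]\equiv[x,y]^q\equiv[x,y^q]\equiv1,$$
because $p$ divides $\binom q2$. Hence $D(C)\leq D_0$, and $|C:D(C)|\geq|X:D(X)|$.

Repeating this replacement with $q=0$ proves (i). In the situation of (iii), we have $X'=K'[B,K]$. If $kb\in C$, then $k$ centralizes $[B,K]$ modulo $Y$, and it centralizes $K'$. So $k\in C$. Thus $C=(C\cap K)\ltimes(C\cap B)$, which proves (iii).

For (ii), take $q=p^2$. Among the subgroups $X\leq K$ normal in $Q$ that maximize $|X:D(X)|$, choose a minimal one. Since $Y$ above could be chosen normal in $Q$, the group $D=D(X)$ is central in $X$. Then $(X')^q=1$, and $x\mapsto x^{q^2}$ is an endomorphism with image $D^q$. If $X_1$ is its kernel, then $D(X_1)$ lies in $\{y\in D:y^q=1\}$, which has index $|X:X_1|$ in $D$. By minimality, $X_1=X$. Finally, $\ell(X)\geq\ell(K/D(K))\geq d(K)$.
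\end{proof}

\begin{lemma}\label{lem:height}
Let $M$ be a $Q$-module and let $K\trianglelefteq Q$.
\begin{enumerate}
\item[(i)] If $K$ has derived length at most $n$, then it contains a subgroup $K_0\trianglelefteq Q$ of height at most $4^n$ on $M$ with $\ell(K/K_0)\leq(5^n-1)\ell(M)$.
\item[(ii)] If $K$ is abelian and $k\geq64$, then it contains a subgroup $K_0\trianglelefteq Q$ of height at most $k$ on $M$ with $\ell(K/K_0)\leq1024\,\ell(M)/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The case $n=0$ is trivial. Let $K_1\leq K'$ be given by induction, and let $M^*$ be the direct sum of the factors of the series $M\geq[M,K_1]\geq[M,K_1,K_1]\geq\cdots$. Let $\bar K$ be the image of $K$ in $\Aut(M^*)$, and put $X=\bar K\ltimes M^*$. By Lemma \ref{lem:mono},
$$\ell(X)-\tau(X)\leq\ell(\bar K')+\ell(M)\leq5^{n-1}\ell(M).$$
So $\ell(X/X_{\geq1/2})\leq4\cdot5^{n-1}\ell(M)$ by \eqref{eq:defect}. Let $K_0$ be the preimage of $\bar K\cap X_{\geq1/2}$. It is normal in $Q$, since $Q$ acts on $X$ by automorphisms. It has height at most $4$ on $M^*$, since $X_{\geq2}=1$. Hence it has height at most $4^n$ on $M$.

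(ii) Suppose that $K$ has height exactly $h>k$, and let $I$ be its augmentation ideal. One of the modules $I^{16i}M/I^{16i+16}M$ with $0\leq i<\lfloor h/64\rfloor$ has length at most $128\,\ell(M)/h$. Applying (i) to it, we get $K_0\trianglelefteq Q$ with $\ell(K/K_0)\leq512\,\ell(M)/h$, whose augmentation ideal $I_0$ satisfies $I_0^4I^aM\leq I^{a+16}M$ for $a=16i$. By commutativity, this holds for all $a\geq16i$. So $K_0$ has height at most $16i+4\lceil h/16\rceil\leq h/2$. Now repeat, and sum the geometric series.
\end{proof}

The next lemma is a variant of Flanders' theorem \cite{flanders} on spaces of matrices of bounded rank.

\begin{lemma}\label{lem:orbits}
Let $B$ be abelian of height at most $k$ on $M$, and suppose that every $B$-orbit in $M$ has at most $p^\rho$ elements. Then $B$ has a subgroup $B^*$ such that $\ell(B/B^*)\leq2k\rho$ and $\ell([M,B^*])\leq2k\rho$.
\end{lemma}

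\begin{proof}
First let $k\leq2$. In this case we prove both bounds with $2\rho$. Let $m_1,\dots,m_s$ generate $M$ as an abelian group, and put $f_i(x)=[m_i,x]$. Every sum of the $f_i$ is a homomorphism $B\to M$ whose image has length at most $\rho$. Put $B_0=B$, $U_0=0$, and
$$U_i=U_{i-1}+f_i(B_{i-1}),\qquad B_i=\{x\in B_{i-1}:f_i(x)\in U_{i-1}\}.$$
Then $B_{i-1}/B_i$ and $U_i/U_{i-1}$ have the same length $\rho_i$, and $[M,B_s]\leq U_s$. It suffices to show that $\sum\rho_i\leq2\rho$.

Suppose that a sum $f$ of the $f_j$ induces a map $B_i\to M/U_i$ whose image has length $\lambda$. Regard $f$ and $f+f_i$ as maps $B_{i-1}\to M/U_{i-1}$. They agree on $B_i$, so the intersection of their images has length at least $\lambda$. The sum of their images has length at least $\lambda+\rho_i$. Hence one of the two images has length at least $\lambda+\rho_i/2$. Descending from $i=s$, we get $\rho\geq\frac12\sum\rho_i$.

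If $k>2$, apply induction to the module $[M,B]$ to get a subgroup $B^\circ$. Then apply the first case to $B^\circ$ acting on $M/[M,B,B^\circ]$.
\end{proof}

\begin{lemma}\label{lem:beta}
Let $X\trianglelefteq Q$, and let $\beta$ be the largest length of an abelian normal subgroup of $Q$ contained in $X$. Then $\tau(X/X_{\geq1/2})\leq c_0\beta$, where $c_0=2^{14}$. In particular, if $X$ has derived length at most $n$, then
$$\beta\geq\frac{\ell(X)-2\tau(X)}{c_0n}.$$
\end{lemma}

\begin{proof}
Put $N=X_{\geq1/2}$ and $K/N=(X/N)_{\geq1/2}$, so that $K$ has derived length at most $4$. Let $A$ be maximal among the abelian normal subgroups of $Q$ contained in $X$. Then $C_X(A)=A$. By Lemma \ref{lem:height}(i), $K$ contains $K_0\trianglelefteq Q$ of height at most $256$ on $A$ with $\ell(K/K_0)\leq625\beta$. Then $\gamma_{256}(K_0)\leq C_X(A)=A$, so $\gamma_{512}(K_0)=1$.

Let $w$ be the filtration of $X$ that equals $i$ on $\gamma_i(K_0)\smallsetminus\gamma_{i+1}(K_0)$ and vanishes outside $K_0$. Let $v$ be the optimal filtration of $X$. By Lemma \ref{lem:opt},
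$$\tfrac12\ell(K_0N/N)\leq\sum_{v<1}w(1-v)\leq\sum_{v>1}w(v-1)\leq512\,\ell(X_{\geq1})\leq512\beta .$$
Hence $\tau(X/N)\leq8\ell(K/N)\leq8(625+1024)\beta\leq c_0\beta$. For the last statement, note that $X/N$ has an abelian section of length at least $(\ell(X)-2\tau(X))/n$.
\end{proof}

\section{Large subgroups of class two}\label{sec:two}

We now show that a $p$-group cannot have many layers whose length is comparable to $\tau(G)$. If it did, we could split off many abelian subgroups in succession. From the $s$-th of them we could then add a portion of about $1/s$ to a single abelian section, and the harmonic series diverges. The extremal choices in the proof are in the style of Chermak and Delgado \cite{cd}.

\begin{proposition}\label{prop:layers}
For every $0<\delta\leq1$ there is an integer $L$, independent of $p$, such that no $p$-group $G\neq1$ has normal subgroups $1=N_0\leq\dots\leq N_L=G$ with all factors $N_i/N_{i-1}$ metabelian of length at least $\delta\tau(G)$.
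\end{proposition}

\begin{proof}
Suppose that such a series is given. Throughout the proof we measure $\ell$ and $\tau$ in units of this initial value of $\tau(G)$. The inequalities we use are homogeneous, so they are unaffected. Every section now has $\tau\leq1$, and every factor has length between $\delta$ and $2$. Put
$$\delta_1=\delta/(4c_0),\qquad\theta=\delta_1^3/2^{12}.$$

\smallskip\noindent\emph{Step 1: making $\tau$ almost constant.}
In Step 4 we define an integer-valued function $F(j)\geq\max\{j,4/\delta\}$ which depends only on $\delta$. The function $\sigma(j)=\min_a\tau(N_{a+j}/N_a)$ is nondecreasing and takes values in $[0,1]$. So if $L$ is large enough, one of the numbers $j=1,F(1),F(F(1)),\dots$ satisfies $F(j)\leq L$ and $\sigma(F(j))\leq\sigma(j)+\theta$. Fix this $j$. Keeping the unit, replace $G$ by a section $N_{a+F(j)}/N_a$ that attains $\sigma(F(j))$, and renumber the series. Every block of $j$ consecutive factors now has $\tau\geq\tau(G)-\theta$. For a section $R$ of $N_{mj}$, it follows that
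\begin{equation}\label{eq:plateau}
\ell(R)>\ell(N_{mj})-m\theta\quad\Longrightarrow\quad\tau(R)\geq\tau(G)-2\theta .
\end{equation}
Indeed, $R$ induces a section of each of the first $m$ blocks. One of these falls short of its block by less than $\theta$, and Lemma \ref{lem:mono}(i) applies.

By Lemma \ref{lem:beta}, $G$ has an abelian normal subgroup $A$ with $\delta_1\leq\ell(A)\leq1$. We call $(Q,M)$ a \emph{$D$-pair} if $Q=H/V$ with $A\leq V\trianglelefteq H\leq G$ and $\ell(G)-\ell(Q)\leq D$, and $M$ is a quotient of the $H$-module $A$ on which $V$ acts trivially. Put
$$\delta_2=\theta/(4jc_0),\qquad k=\lceil2048/\delta_2\rceil,\qquad\kappa=k^3+k+16 .$$

\smallskip\noindent\emph{Step 2: splitting off an abelian subgroup.}
Let $\eps>0$, and let $(Q,M)$ be a $D$-pair with $\ell(M)\geq\delta_1/2+\eps$. Put $m=\lceil2(D+2)/\theta\rceil$ and $n=mj$, and assume that $F(j)\geq n$. We construct $R\trianglelefteq Q$ and subgroups $B$ and $Q^*$ of $\bar Q=Q/R$ such that, with $\bar M=M/[M,R]$:
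\begin{enumerate}
\item[(a)] $\ell([M,R])\leq\eps$;
\item[(b)] $B$ is abelian and normal in $\bar Q$, it has length at least $\delta_2/2$, and it acts faithfully on $\bar M$ with height at most $k$;
\item[(c)] $\ell(B\cap Q^*)\leq\eps$, and $(Q^*,\bar M)$ is a $D^*$-pair, where $D^*$ depends only on $\delta,j,D,\eps$.
\end{enumerate}

Let $N$ be the image of $H\cap N_n$ in $Q$. It is a section of $N_n$, and $\ell(N_n)-D\leq\ell(N)\leq2n$. Put $\alpha=2n/\eps$. Among the normal subgroups of $Q$ contained in $N$, choose $R$ to maximize $\ell(R)-\alpha\ell([M,R])$. Comparison with the trivial subgroup gives (a).

Write $\bar M=A/U$, and let $\tilde R$ be the preimage of $R$ in $H$. Then $\bar M$ is a central subgroup of $\tilde R/U$ of length at least $\delta_1/2$, and the quotient $\tilde R/A$ maps onto $R$. By Lemma \ref{lem:mono},
$$\tau(R)\leq\tau(G)-\delta_1^3/2^{10}<\tau(G)-2\theta .$$
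So \eqref{eq:plateau} gives $\ell(N/R)\geq m\theta-D\geq2+m\theta/2$. The group $N/R$ has derived length at most $2mj$. By Lemma \ref{lem:beta}, it contains an abelian normal subgroup of $\bar Q$ of length at least $\delta_2$. By Lemma \ref{lem:height}(ii), this in turn contains $B\trianglelefteq\bar Q$ of length at least $\delta_2/2$ and of height at most $k$ on $\bar M$.

For $B_1\leq B$, put $g(B_1)=\ell(B_1)-\alpha\ell([\bar M,B_1])$. We have $g(B_1B_2)+g(B_1\cap B_2)\geq g(B_1)+g(B_2)$. So $g$ has a largest maximizer, and this is normal in $\bar Q$. By the choice of $R$, its $g$-value is at most zero. Thus
$$\ell(B_1)\leq\alpha\,\ell([\bar M,B_1])\qquad\text{for all }B_1\leq B.$$
In particular $B$ is faithful, which completes (b). Combined with Lemma \ref{lem:orbits}, this inequality shows that in every $B_1\leq B$, the stabilizer of some element of $\bar M$ has length at most
$$\Bigl(1-\frac1{2k(1+\alpha)}\Bigr)\ell(B_1).$$
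Since $\ell(B)\leq1$, there are $t$ elements of $\bar M$ whose common stabilizer in $B$ has length at most $\eps$, where $t$ depends only on $k,\alpha,\eps$. Let $Q^*$ be their common stabilizer in $\bar Q$. Then (c) holds with $D^*=D+2n+t$.

\smallskip\noindent\emph{Step 3: enlarging an abelian section.}
Keep the notation of Step 2. Let $K\leq Q^*$ have class at most two and height at most $h$ on $\bar M$. We show that $Q$ has a subgroup $\hat K$, of class at most two and of height at most $h+\kappa$ on $M$, with
\begin{equation}\label{eq:gain}
\ell(\hat K/\hat K')\geq\ell(K/K')+\frac{\delta_2}{4hk}-26\eps .
\end{equation}

Let $I\subseteq\End(\bar M)$ be the image of the augmentation ideal of $B$, so that $I^k=0$. The subgroups $\{b\in B:b-1\in I^i\}$ form a series in $B$ whose factors embed $K$-equivariantly in the groups $I^i/I^{i+1}$. Acting by conjugation, $K$ has height at most $2h$ on $\End(\bar M)$, and hence at most $2hk$ on $B$. So some $K$-submodule $B_1\leq B$ has $\ell(B_1/[B_1,K])\geq\delta_2/(4hk)$. Apply Lemma \ref{lem:thompson}(iii) to $K\ltimes B_1$ to get $K_0\ltimes B_0$, and let $X=K_0B_0\leq\bar Q$. By (c),
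$$\ell(X/X')\geq\ell(K/K')+\frac{\delta_2}{4hk}-\eps .$$

To bound the height of $X$, let $I_0$ and $J_0$ be the images in $\End(\bar M)$ of the augmentation ideals of $B_0$ and $K_0$. The group $K_0$ has height at most $2$ on $B_0$. So it has height at most $i+1$ on $I_0^i/I_0^{i+1}$, which is a quotient of $B_0^{\otimes i}$. Hence it has height at most $k^2$ on $I_0$. For $x\in K_0$ and $u\in I_0$ we have
$$(x-1)u=(xux^{-1})(x-1)+(xux^{-1}-u).$$
In a product of elements of $I_0$ and $J_0$, use this identity to move the factors from $J_0$ to the right. The number of factors from $I_0$ is unchanged. In a nonzero term, each of them absorbs fewer than $k^2$ factors from $J_0$. Since $I_0^k=J_0^h=0$, a nonzero product has fewer than $k$ factors from $I_0$ and fewer than $h+k^3$ factors from $J_0$. So $X$ has height at most $h+k^3+k$ on $\bar M$.

Apply Lemma \ref{lem:thompson}(i) to the preimage of $X$ in $Q$. Then apply Lemma \ref{lem:height}(i) to the resulting group of class at most two, acting on $[M,R]$. We lose at most $25\eps$ in length, and obtain a subgroup $\hat K$ of height at most $16$ on $[M,R]$. It has the required properties.

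\smallskip\noindent\emph{Step 4: conclusion.}
Choose an integer $J$ and then $\eps$ such that
$$\frac{\delta_2}{4k\kappa}\sum_{s=1}^J\frac1s>2,\qquad\eps=\frac{\delta_1}{26J}.$$
Starting from the $1$-pair $(G/A,A)$, apply Step 2 a total of $J$ times, each time passing from $(Q,M)$ to $(Q^*,\bar M)$. The condition on $\ell(M)$ holds throughout, by (a). The integers $n$ that occur depend only on $\delta$ and $j$. We define $F(j)$ to be the maximum of these integers and $\lceil4/\delta\rceil$.

Now start from the trivial subgroup in the last pair, and apply Step 3 to the $J$ stages in reverse order. In the $s$-th application we can take $h=s\kappa$. By \eqref{eq:gain}, we obtain an abelian section of $G$ of length greater than $2-26J\eps\geq1$. This contradicts $\tau(G)\leq1$.
\end{proof}

\begin{theorem}\label{thm:classtwo}
Let $G$ be a $p$-group, and let $\beta$ be the largest length of an abelian normal subgroup of $G$. Then:
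\begin{enumerate}
\item[(i)] $\ell(G)=O(\tau(G))$;
\item[(ii)] $G$ has a characteristic subgroup $K$ of class at most two with $\ell(G/K)=O(\beta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $L$ be given by Proposition \ref{prop:layers} for $\delta=1/16$. Put $N_0=1$ and $N_{i+1}/N_i=(G/N_i)_{\geq1/2}$. If $\tau(G/N_L)>\tau(G)/2$, then by Lemmas \ref{lem:opt}(iii) and \ref{lem:mono}(i), each of the first $L$ factors has length at least $\tau(G)/16\geq\tau(N_L)/16$. This is impossible. So $\tau(G/N_L)\leq\tau(G)/2$, while $\ell(N_L)\leq2L\tau(G)$. By induction, $\ell(G)\leq4L\tau(G)$.

By (i) and Lemma \ref{lem:beta}, we have $\ell(G/G_{\geq1/2})=O(\beta)$. Moreover,
$$\tfrac29\,\ell(G_{\geq1/2}/G_{\geq2/3})\leq\sum_{v<1}v(1-v)=\sum_{v>1}v(v-1)\leq2\beta .$$
So we can take $K=G_{\geq2/3}$.
\end{proof}

\section{Construction of characteristic series}\label{sec:series}

We now bound the invariant $\nu_p$ of Definition \ref{def:nu}. Clearly $p^{\nu_p(G)}$ divides $|G|$. For a characteristic subgroup $N$, concatenating series gives
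$$\nu_p(G)\leq\nu_p(N)+\nu_p(G/N).$$
An elementary abelian $p$-subgroup splits along any series, so its rank is at most $\nu_p(G)$. If a factor $N_i/N_{i-1}$ is an abelian $p$-group, insert the preimage of $\Omega_1(N_i/N_{i-1})$ into the series. The lower of the two new factors contributes at most the rank of $G$, and the upper one contributes zero. In particular, $\nu_p(E)\leq2r$ for a metabelian $p$-group $E$ of rank at most $r$.

Theorem \ref{thm:classtwo} involves the orders of abelian subgroups. Our first task is to pass from orders to ranks.

\begin{lemma}\label{lem:iso}
A $p$-group $K$ of class at most two has a characteristic abelian subgroup $B$ with $\ell(K)\leq d(K)+2\ell(B)$.
\end{lemma}

\begin{proof}
Write $V=K/Z(K)$ additively. The commutator pairing vanishes on $V_0=\sum_ip^{\lceil i/2\rceil}\Omega_i(V)$. A cyclic summand of $V$ of length $i$ meets $V_0$ in length at least $\lfloor i/2\rfloor$. Take $B$ to be the preimage of $V_0$.
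\end{proof}

\begin{proposition}\label{prop:bottom}
A $p$-group $S$ of rank $r$ has a characteristic subgroup $E$ of class at most two such that $\ell(E')=O(r)$ and every normal subgroup of $S/E$ is generated by $O(r)$ elements.
\end{proposition}

\begin{proof}
Let $E_0$ have largest order among the normal subgroups of class at most two and exponent at most $p^4$. We first show that
\begin{equation}\label{eq:bounded}
\ell(K)\leq\ell(E_0)+O(r)\quad\text{for every }K\trianglelefteq S\text{ of exponent at most }p^8 .
\end{equation}
The abelian subgroups of $K$ have length at most $8r$. By Theorem \ref{thm:classtwo}(ii) and Lemma \ref{lem:iso}, $K$ has a characteristic subgroup $K_1$ with $\ell(K)\leq d(K_1)+O(r)$. By Lemma \ref{lem:thompson}(ii), $d(K_1)\leq\ell(E_0)$. This proves \eqref{eq:bounded}. Applying Lemma \ref{lem:thompson}(ii) in $S/E_0$ and then \eqref{eq:bounded}, we see that every normal subgroup of $S/E_0$ is generated by $O(r)$ elements.

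To make $E_0$ characteristic, we use an argument in the spirit of Bergman and Lenstra \cite{bl}. For normal subgroups $K$ and $N$, put $\partial(K,N)=\ell(K)+\ell(N)-2\ell(K\cap N)$. Let $f(K)$ be the average of $\partial(K,\varphi(E_0))$ over $\varphi\in\Aut(S)$. Applying \eqref{eq:bounded} to $E_0\varphi(E_0)$ gives $f(E_0)=O(r)$. Since $f(K_1K_2)+f(K_1\cap K_2)\leq f(K_1)+f(K_2)$, there is a least normal subgroup $K$ minimizing $f$. It is characteristic, so $\partial(K,E_0)=f(K)=O(r)$.

As $\ell(E_0')\leq4r$, the group $K$ has an abelian section of length $\ell(K)-O(r)$. By \eqref{eq:defect}, its optimal filtration satisfies $\sum(1-v)^2=O(r)$. Put $E=K_{\geq2/3}$. Then $K/E$ and $E'\leq K_{\geq4/3}$ have length $O(r)$. It follows that $\ell(E_0E/E)=O(r)$, so the bound on generators passes from $S/E_0$ to $S/E$.
\end{proof}

In the next proof we use Alperin's theorem \cite{alperin}: if $B$ is maximal among the abelian normal subgroups of exponent at most $p^2$ in a $p$-group $Y$, then $B$ contains every element of order at most $p^2$ in $C_Y(B)$.

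\begin{proposition}\label{prop:top}
If every normal subgroup of a $p$-group $Q$ is generated by $s$ elements, then $\nu_p(Q)=O(s)$.
\end{proposition}

\begin{proof}
Let $B$ be maximal among the characteristic abelian subgroups of exponent at most $p^2$. For a subgroup $X$ with $B\leq Z(X)$, put
$$\Delta(X)=\{x\in X:\ xB\in\Omega_1(Z(X/B)),\ x^{p^2}=1\}.$$
The first condition defines a group of class at most two whose commutators have order at most $p$. On this group the map $x\mapsto x^{p^2}$ is a homomorphism, so $\Delta(X)$ is a subgroup.

Put $C=C_Q(B)$, $\Delta=\Delta(C)$ and $Y=C_Q(\Delta)$. By the maximality of $B$, we have $Y\cap\Delta=Z(\Delta)=B$. If the normal subgroup $\Delta(Y)/B$ of $C/B$ were nontrivial, it would meet the center, giving an element of $Y\cap\Delta$ outside $B$. So $\Delta(Y)=B$. Hence $B$ is maximal among the abelian normal subgroups of $Y$ of exponent at most $p^2$. By Alperin's theorem, $\Omega_1(Y)=\Omega_1(B)$. The series $1\leq\Omega_1(B)\leq Y\leq Q$ now gives $\nu_p(Q)\leq s+\ell(Q/Y)$.

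The $Q$-module $M=B\oplus\Delta/B$ has length at most $3s$ and exponent at most $p^2$. Let $Y_1$ be the kernel of the action. Then $Y_1/Y$ embeds in the elementary abelian group $\Hom(\Delta/B,B)$, so $\ell(Y_1/Y)\leq s$. Let $A$ be an abelian normal subgroup of $Q/Y_1$. By Lemma \ref{lem:height}(i), it contains $A_0\trianglelefteq Q/Y_1$ of height at most $4$ on $M$ with $\ell(A/A_0)\leq12s$. By the binomial theorem, $A_0$ has exponent at most $p^3$. So $\ell(A)\leq15s$. Theorem \ref{thm:classtwo}(ii) and Lemma \ref{lem:iso} now give $\ell(Q/Y_1)=O(s)$.
\end{proof}

\begin{theorem}\label{thm:nup}
If $S$ is a $p$-group of rank $r$, then $\nu_p(S)=O(r)$.
\end{theorem}

\begin{proof}
Let $E$ be as in Proposition \ref{prop:bottom}. Then $\nu_p(E)\leq2r$, and $\nu_p(S/E)=O(r)$ by Proposition \ref{prop:top}.
\end{proof}

For solvable groups we need two standard facts. The first is due to Hall and Higman \cite{hh}: if $G$ is solvable, $O_{p'}(G)=1$ and $P=O_p(G)$, then $G/P$ acts faithfully on $P/\Phi(P)$. The second is due to P\'alfy \cite{palfy} and Wolf \cite{wolf}: a solvable group $Y$ with a faithful completely reducible $\bbF_pY$-module $V$ has order at most $|V|^{9/4}$. By passing to composition factors, we see that the same bound holds for any faithful $V$ when $O_p(Y)=1$.

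\begin{lemma}\label{lem:rank}
Let $Y$ be solvable with $O_p(Y)=1$, and let $V$ be a faithful $\bbF_pY$-module. If $X\leq Y$ is a $p$-subgroup with $\dim[V,x]\leq\rho$ for all $x\in X$, then $\ell(X)\leq18\rho$.
\end{lemma}

\begin{proof}
We compute dimensions over $\bar\bbF_p$, and begin with a known estimate (compare \cite{fgg}). Let $T\langle x\rangle\leq GL(W)$ be irreducible, where $x$ is a $p$-element and $T=[T,x]\neq1$ is a nilpotent $p'$-group. We claim that $\dim[W,x]\geq\frac14\dim W$.

If $[Z(T),x]\neq1$, then $x$ permutes the weight spaces of $[Z(T),x]$ and fixes none of them, and the claim follows. Otherwise $Z(T)$ acts by scalars. If $x$ centralized the second center $Z_2(T)$, then so would $T=[T,x]$, and $T$ would be abelian and hence trivial. So there is $y\in Z_2(T)$ with $u=[y,x]\neq1$. The element $u\in Z_2(T)$ is either a scalar, or is conjugate to $\zeta u$ for a scalar $\zeta\neq1$. Hence $\frac12\dim W\leq\dim[W,u]\leq2\dim[W,x]$, which proves the claim.

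The Fitting subgroup $F$ of $Y$ is a $p'$-group on which $X$ acts faithfully. Applying the claim to the composition factors of $V$ under $[F,x]\langle x\rangle$, we get $\dim[V,[F,x]]\leq4\rho$ for all $x\in X$. Put $F_1=[F,X]$, and write $V$ as a direct sum of irreducible $F$-modules. Since $[F,x]$ is normal in $F$, the space $[V,[F,x]]$ is the sum of the summands on which $[F,x]$ acts nontrivially. If $F_1$ acts nontrivially on a summand, then the elements $x$ for which $[F,x]$ acts trivially on it form a proper subgroup of $X$. Averaging over $X$ gives $\dim[V,F_1]\leq8\rho$.

Since $F=F_1C_F(X)$, the group $X$ acts faithfully on $F_1$, so $O_p(F_1X)=1$. The kernel of $F_1X$ on $[V,F_1]$ meets $F_1$ trivially, and is therefore trivial. The P\'alfy--Wolf bound gives $|X|\leq p^{18\rho}$.
\end{proof}

\begin{theorem}\label{thm:nusolv}
If $G$ is solvable and its Sylow $p$-subgroups have rank $r$, then $\nu_p(G)=O(r)$.
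\end{theorem}

\begin{proof}
We may assume that $O_{p'}(G)=1$. Put $P=O_p(G)$ and $V=P/\Phi(P)$. Let $S$ be a Sylow $p$-subgroup, and let $E\leq S$ be as in Proposition \ref{prop:bottom}. The image of $E\cap P$ in $V$ has codimension at most $d(PE/E)=O(r)$, and $[E\cap P,E]\leq E'$. So $\dim[V,x]=O(r)$ for all $x\in E$. By Lemma \ref{lem:rank}, $\ell(EP/P)=O(r)$. Hence every normal subgroup of $S/P$ is generated by $O(r)$ elements. By Proposition \ref{prop:top}, $S/P$ has rank $O(r)$.

Let $G_1$ be the quotient of $G/P$ by $O_{p'}(G/P)$, and let $P_1=O_p(G_1)$. Then $P_1$ is isomorphic to a normal subgroup of $S/P$, so its rank and $d(P_1)$ are $O(r)$. The two facts quoted above give $|G_1/P_1|\leq p^{9d(P_1)/4}$. By Theorem \ref{thm:nup},
$$\nu_p(G)\leq\nu_p(P)+\nu_p(P_1)+\nu_p(G_1/P_1)=O(r).\qedhere$$
\end{proof}

\section{Constructions of the free actions}\label{sec:actions}

Let $\cH$ be a family of subgroups of $G$, closed under conjugation and taking subgroups. Homomorphisms $\alpha_H:H\to\Gamma$, for $H\in\cH$, are called \emph{compatible} if $\alpha_K\circ c_g$ and $\alpha_H$ are conjugate in $\Gamma$ whenever $gHg^{-1}\leq K\in\cH$. \"Unl\"u and Yal\c c\i n deduced the following theorem from the work of L\"uck and Oliver \cite{lo}.

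\begin{theorem}[{\cite[Corollary 4.4]{uy}; see also \cite[Theorem 4.1]{yalcin}}]\label{thm:lo}
Let $M$ be a closed smooth $G$-manifold with isotropy subgroups in $\cH$. Let $(\alpha_H)$ be compatible homomorphisms to a finite group $\Gamma$, and let $W$ be a nonzero unitary representation of $\Gamma$. Then $G$ acts smoothly on some product $M\times\bbS^n$ in such a way that the projection to $M$ is equivariant, and each $G_x$ acts on $\{x\}\times\bbS^n$ as on the unit sphere in a multiple of $\alpha_{G_x}^*W$.
\end{theorem}

We apply this with $\Gamma$ a product of wreath products. Wreath products are also used in \cite{uy}, and the representations below are relative versions of the reduced regular representations used there.

\begin{lemma}\label{lem:step}
Let $M$ be a closed smooth $G$-manifold whose isotropy subgroups have prime power order. For each $p$ in a nonempty finite set $\pi$ of primes, let $N_p\trianglelefteq G$ and $m_p\geq1$ be such that $|H\cap N_p|\leq p^{m_p}$ for every $p$-subgroup $H$ fixing a point. Then $G$ acts smoothly on some $M\times\bbS^n$, covering the action on $M$, so that these inequalities hold with $m_p-1$ in place of $m_p$.
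\end{lemma}

\begin{proof}
Let $\cH$ be the family of subgroups fixing a point of $M$. For $p\in\pi$, put $\Lambda_p=G/N_p\times\{1,\dots,p^{m_p}\}$. Let $\Gamma_p$ be the group of permutations of $\Lambda_p$ that cover a left translation of $G/N_p$, and let $W_p$ be the kernel of $\bbC[\Lambda_p]\to\bbC[G/N_p]$. Put $\Gamma=\prod_{p\in\pi}\Gamma_p$ and $W=\bigotimes_{p\in\pi}W_p$.

Let $H\in\cH$ be a $p$-group with $p\in\pi$. Every point of $G/N_p$ has stabilizer $H\cap N_p$ in $H$, and the order of this group divides $p^{m_p}$. So the action of $H$ on $G/N_p$ lifts to a free action on $\Lambda_p$, and any two free lifts are conjugate in $\Gamma_p$. Let $\alpha_H:H\to\Gamma_p\leq\Gamma$ be such a lift. For the other members of $\cH$, let $\alpha_H$ be trivial. Suppose that $gHg^{-1}\leq K$ are $p$-groups in $\cH$, and let $\gamma\in\Gamma_p$ cover $gN_p$. Then $c_\gamma^{-1}\circ\alpha_K\circ c_g$ is another free lift for $H$. So the family is compatible, and we can apply Theorem \ref{thm:lo}.

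Suppose that a $p$-subgroup $H$ with $|H\cap N_p|=p^{m_p}$ fixes $x\in M$. Then $G_x$ is a $p$-group, and $H\cap N_p$ is transitive on every fiber of $\Lambda_p\to G/N_p$. So it fixes no nonzero vector of $W_p$. Since $\alpha_{G_x}^*W$ is a multiple of $\alpha_{G_x}^*W_p$, the group $H$ fixes no point of $\{x\}\times\bbS^n$.
\end{proof}

\begin{proposition}\label{prop:tower}
Let $M$ be a closed smooth $G$-manifold whose isotropy subgroups have prime power order, and let $k=\max_p\nu_p(G)$. Then $G$ acts freely and smoothly on $M\times\bbS^{n_1}\times\dots\times\bbS^{n_k}$ for some $n_1,\dots,n_k\geq1$.
\end{proposition}

\begin{proof}
For each prime $p$ dividing $|G|$, choose a series $(N_i)$ attaining $\nu_p(G)$, with integers $m_i$ as in Definition \ref{def:nu}. Suppose that every $p$-subgroup $H$ fixing a point meets $N_{i-1}$ trivially. Then $|H\cap N_i|\leq p^{m_i}$. After $m_i$ applications of Lemma \ref{lem:step}, every such subgroup meets $N_i$ trivially. So $\nu_p(G)$ applications remove all nontrivial $p$-subgroups from the isotropy. Each application serves all the remaining primes at once.
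\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p}]
Take $M$ to be a point in Proposition \ref{prop:tower}, and apply Theorem \ref{thm:nup}.
\end{proof}

For Theorem \ref{thm:solv} we need a different starting manifold. It comes from a theorem of Hambleton and Yal\c c\i n, by the usual thickening argument.

\begin{lemma}\label{lem:start}
Every finite group $G\neq1$ acts smoothly on a product of two spheres with isotropy subgroups of prime power order.
\end{lemma}

\begin{proof}
By \cite[Theorem B]{hy}, applied to the restrictions of the regular representation to the Sylow subgroups, there is a finite $G$-CW-complex $X\simeq\bbS^n$, with $n\geq3$, whose isotropy subgroups have prime power order. Up to $G$-homotopy equivalence, we can take $X$ to be an invariant finite polyhedron in an orthogonal representation of dimension $m\geq2\dim X+3$. Let $T$ be a small smooth invariant regular neighborhood of $X$. Every isotropy subgroup of $T$ is contained in one of $X$. Moreover, $T\simeq\bbS^n$ is parallelizable and $\partial T$ is simply connected.

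Choose an embedding of $\bbS^n$ in the interior of $T$ which is a homotopy equivalence. Its normal bundle is stably trivial and has rank greater than $n$, so it is trivial. The complement of an open tubular neighborhood is a simply connected $h$-cobordism. Hence the $G$-manifold $\partial T$ is diffeomorphic to $\bbS^n\times\bbS^{m-n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solv}]
By Lemma \ref{lem:start} and Proposition \ref{prop:tower}, the group $G$ acts freely and smoothly on a product of $2+\max_p\nu_p(G)$ spheres. By Theorem \ref{thm:nusolv}, this number is $O(r)$.
\end{proof}

\end{document}
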